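# The Complexity of a Single Cell, and Proximity Graphs of Moving Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a set of $n$ semi-algebraic surfaces of constant description complexity, in general position in $\mathbb R^d$. We show that a single cell of their arrangement, and the zone of one further surface, have complexity $O(n^{d-2}\lambda_q(n))$, where $\lambda_q$ is the Davenport–Schinzel function and $q$ is a constant. This is the conjectured form of the bound. The best published bound for $d\ge3$ is $O(n^{d-1+\varepsilon})$. The result follows from a more general theorem on regions that consist of few cells.

We also consider proximity graphs of $n$ moving points in the plane. The outer boundary of their alpha-shape changes $O(n\lambda_q(n))$ times. In contrast, their relative neighborhood graph can change $\Theta(n^3)$ times, even at constant velocities. This answers a question of Agarwal, Gao, Guibas, Kaplan, Rubin and Sharir in the negative.

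## 1 Introduction

Let $\Sigma$ be a set of $n$ *surfaces* in $\mathbb R^d$, $d\ge2$. A surface is a closed semi-algebraic set of dimension at most $d-1$, defined by at most $b$ polynomials of degree at most $b$. It may have a boundary and singular points. The *cells* of $\Sigma$ are the connected components of $\mathbb R^d\setminus\bigcup\Sigma$. The *zone* of a set $Z$ is the union of the cells that meet $Z$.

We assume *general position*: no point lies on $d+1$ surfaces, and whenever $d$ surfaces share a point, they are smooth hypersurfaces near it and have independent normals. Such a point is a *vertex*. Small generic translations enforce this assumption. As usual, we measure the complexity of a region by the number of vertices on its boundary; see [20] for the reduction of general face counts to vertex counts.

The whole arrangement can have $\Theta(n^d)$ vertices, but many problems concern only one cell. The placements that a robot with $d$ degrees of freedom can reach form one cell, and the outer face of a set of moving planar shapes stays in one cell of space-time. It has long been conjectured that one cell has complexity $O(n^{d-2}\lambda_q(n))$ for a constant $q$; see [20]. Here $\lambda_q(n)$ is the maximum length of an $(n,q)$-Davenport–Schinzel sequence. There is a lower bound of $\Omega(n^{d-1}\alpha(n))$, where $\alpha$ is the inverse Ackermann function, even for simplices [20].

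**Related work.** Guibas, Sharir and Sifrony [14] proved the conjecture in the plane. A bound of $O(n^{d-1}\log n)$ was obtained for a cell among simplices [8] and for the zone of a surface among hyperplanes [7]. For curved surfaces, the bound $O(n^{d-1+\varepsilon})$ was first proved for the special case of lower envelopes [15, 19]. Halperin and Sharir [16] extended it to a single cell and a zone in $\mathbb R^3$, and Basu [9] to a single cell in every dimension. Agarwal, Ezra and Sharir [1] replaced $n^\varepsilon$ by a polylogarithmic factor for lower envelopes in $\mathbb R^3$ in which any three patches meet at most twice.

In kinetic geometry, bounds of the form $O(n\lambda_q(n))$ usually come from a reduction to envelopes of univariate functions. Agarwal et al. [2] obtained such a bound for stable Delaunay graphs by replacing the Euclidean disk with a polygon. They asked which other subgraphs of the Delaunay triangulation change a near-quadratic number of times, and named the alpha-shape and the relative neighborhood graph as candidates. For the full triangulation under unit-speed linear motion, Rubin [18] proved a bound of $O(n^{2+\varepsilon})$.

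**Our results.** ***Cells and zones:*** Our main result establishes the conjecture in every dimension.

**Theorem 1.1.** *For every $d\ge2$ and $b$ there are constants $h$ and $q$ such that the following holds. In an arrangement of $n$ surfaces in general position in $\mathbb R^d$, any single cell, and the zone of any further surface, has complexity*
$$n^{d-1}\,2^{O(\alpha(n)^h)}=O\big(n^{d-2}\lambda_q(n)\big).$$

Only two properties of cells and zones are needed. A *region rule* assigns to each $R\subseteq\Sigma$ a union $U(R)$ of cells of $R$, so that $U(R)\subseteq U(R')$ whenever $R'\subseteq R$.

**Theorem 1.2.** *Let $U$ be a region rule such that $U(R)$ has at most $a|R|^{d-1}$ cells for every nonempty $R\subseteq\Sigma$. Then the complexity of $U(\Sigma)$ satisfies the bound of Theorem 1.1, with constants that depend only on $a$, $b$ and $d$.*

For example, the bound holds for a union of $n$ closed semi-algebraic solids of constant description complexity if any $r$ of them leave $O(r^{d-1})$ holes.

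***Moving points:*** Theorem 1.1 implies that the outer boundary of the alpha-shape changes $O(n\lambda_q(n))$ times. The other candidate of [2] behaves very differently. Two points $p,p'$ are adjacent in the *relative neighborhood graph* (RNG) if no point $r$ satisfies $\max\{\|pr\|,\|p'r\|\}<\|pp'\|$.

**Theorem 1.3.** *The maximum number of changes in the RNG of $n$ points moving in the plane at constant velocities is $\Theta(n^3)$. The same holds for algebraic motion of any fixed degree.*

The proof of Theorem 1.2 has three steps. Section 3 reduces the problem to boundary vertices that are far apart along intersection curves. This step adapts the index argument of [15, 16, 19] and the count of extreme vertices in [9, 16]. Section 4 contains the main new argument. Using separators and entropy, it shows that few curves can return to the region at a prescribed sequence of distances. Section 5 shows that a small family of such sequences suffices, using a weighted variant of the interval-chain recursion of Alon et al. [5]; see also [17]. Section 6 treats moving points.

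## 2 Preliminaries

Fix $\Sigma$ and $U$ as in Theorem 1.2. Implied constants depend only on $a$, $b$ and $d$, and logarithms are binary. The $x_1$-axis is chosen generically with respect to $\Sigma$, and *forward* means toward larger $x_1$. We use the standard uniform bounds for semi-algebraic sets [10]. In particular, a surface meets $O(r^{d-1})$ cells of any set of $r$ surfaces.

**Arcs.** The *support* of a vertex is the set of $d$ surfaces through it. At most $s=O(1)$ vertices have the same support.

For a set $J$ of $d-1$ surfaces, consider the points of $\bigcap J$ where these surfaces are smooth and have independent normals. These points form a smooth curve. Cutting it at the critical points of $x_1$, none of which is a vertex, gives $O(1)$ monotone *arcs* with support $J$. Every vertex lies on $d$ arcs, each of which *omits* one surface of its support. That surface is the *label* of the vertex on the arc.

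For $R\subseteq\Sigma$, an *edge* of $R$ joins two vertices of $R$ that are consecutive on an arc. Distances along arcs are measured in edges.

**Sheets.** For a set $\tau\subseteq R$ of $d-2$ surfaces, the *sheet* $G_\tau$ is the graph of all vertices and edges of $R$ whose supports contain $\tau$. Its degrees are at most 4. It is embedded in the regular part of $\bigcap\tau$, which is a 2-manifold of bounded description complexity (the plane if $d=2$). Thus it has bounded genus. Recursive use of the separator theorem [6] gives the following.

> **(S)** For every $\rho\ge1$, a subgraph of a sheet with $V$ vertices can be split into components of at most $\rho^2$ vertices by deleting $O(V/\rho)$ edges.

**Corners.** The surfaces through a vertex divide its neighborhood into $2^d$ *corners*. Likewise, the surfaces containing an arc define $2^{d-1}$ *sides* along it. With respect to each arc through its vertex, a corner lies on one side, and is either *ahead* of the vertex or *behind* it. A *source* is a corner that is ahead on all $d$ arcs. Each vertex has exactly one source.

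A corner is *exposed* in $R$ if it lies in $U(R)$. A vertex is exposed if one of its corners is. Let $X(R)$ be the number of exposed vertices of $R$. Exposure survives the deletion of surfaces outside the support. We also use the following observation.

> **(P)** Suppose that all points of a path, except possibly the last, lie on exactly the same surfaces of $R$, and that these are smooth and transversal along the path. If the first point is in the closure of $U(R)$, then so is the last.

Indeed, membership in the closure is locally constant along such a path before its last point.

## 3 Reduction to Isolated Corners

**Lemma 3.1.** *A set $R\subseteq\Sigma$ of $r$ surfaces has $O(r^{d-1})$ exposed sources.*

*Proof.* Let $V$ be the number of vertices of $R$, and put $W=\bigcup R$. Consider the Mayer–Vietoris spectral sequence of this closed cover, in rational cohomology with compact supports. Its first page is
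$$E_1^{i,j}=\bigoplus_{|J|=i+1}H_c^j\Big(\bigcap J\Big).$$
The term $E_1^{d-1,0}$ has dimension $V$, and all other terms have total dimension $O(r^{d-1})$. Hence $\dim H_c^{d-1}(W)\ge V-O(r^{d-1})$. Since $H_c^{d-1}(\mathbb R^d)=0$, this group injects into $H_c^d(\mathbb R^d\setminus W)$, whose dimension is the number of cells. So $R$ has at least $V-O(r^{d-1})$ cells.

We claim that all but $O(r^{d-1})$ cells contain a source. There are $O(r^{d-1})$ unbounded cells, since they all meet a large sphere. Let $C$ be a bounded cell, and let $p$ minimize $x_1$ on its closure. If $p$ is a vertex, then $C$ contains its source.

Otherwise the set $J$ of surfaces through $p$ has size less than $d$. For each such $J$, fix a semi-algebraic triangulation of a large ball, compatible with $J$, into $O(1)$ smooth open simplices. Near $p$, the cell $C$ contains an open $d$-simplex $\Delta$ incident to $p$. The simplex containing $p$ therefore lies, near $p$, in the closure of $C$, so $p$ is a critical point of $x_1$ on that simplex. By genericity there are $O(1)$ such points for each $J$. The triple $(J,p,\Delta)$ determines $C$, which proves the claim.

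Since $U(R)$ has $O(r^{d-1})$ cells, the other cells contain at least $V-O(r^{d-1})$ of the $V$ sources. ∎

Call an exposed corner *$k$-isolated* if, on one of its arcs, none of the next $k$ vertices in the forward direction has an exposed corner on the same side. There may be fewer than $k$ such vertices. Let $I_k(R)$ be the number of $k$-isolated corners of $R$.

**Lemma 3.2.** *For each constant $c\in(0,1]$ there is a constant $\eta>0$ with the following property. Let $\Sigma'\subseteq\Sigma$ and $|\Sigma'|^{d-1}\le P\le Q$. If $I_k(R)\le P+Qk^{-c}$ for all $R\subseteq\Sigma'$ and $k\ge1$, then $X(\Sigma')=O(P^\eta Q^{1-\eta})$.*

*Proof.* Rank the at most $s2^d$ corners with a given support, first by the $x_1$-coordinate of the vertex, and then by the number of arcs on which the corner is ahead. Break ties arbitrarily.

Consider an exposed corner at a vertex $v$ of $R$ that is neither a source nor $k$-isolated. Choose an arc on which it is behind $v$. One of the next $k$ vertices, say $w$, has an exposed corner on the same side. Let $v'$ be the last vertex in $[v,w]$ that has the same label as $v$.

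If $v'=w$, the support of $v$ already has an exposed corner of higher rank. Otherwise, delete the labels of the vertices in $(v',w]$. These are at most $k$ surfaces, none in the support of $v$. The corner ahead of $v'$ on the given side is then exposed. It has higher rank, also when $v'=v$.

In either case, if we keep each surface independently with probability $1/(k+1)$, the support has an exposed corner of higher rank with probability at least $(k+1)^{-d}/3$. Let $Y_i$ be the maximum, over $R\subseteq\Sigma'$, of the number of supports with an exposed corner of rank at least $i$. By Lemma 3.1, for every $k$,
$$Y_i\le O(P)+Qk^{-c}+3(k+1)^d\,Y_{i+1}.$$
Put $\Lambda=Q/P$. If $Y_{i+1}=O(Q\Lambda^{-\eta})$ with $0<\eta\le1$, then $k=\lceil\Lambda^{\eta/(2d)}\rceil$ gives $Y_i=O(Q\Lambda^{-c\eta/(2d)})$. The lemma follows, since $Y_{s2^d+1}=0$ and $X(\Sigma')\le sY_1$. ∎

**Corollary 3.3.** *There is a constant $t\ge2$ such that $X(R)<t^d/d$ for every $R\subseteq\Sigma$ with $|R|\le dt$.*

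*Proof.* Vertices whose corners are $k$-isolated on the same side of the same arc are more than $k$ apart. For $r$ surfaces this gives $I_k=O(r^{d-1}+r^d/k)$. By Lemma 3.2 they have $O(r^{d-\eta})$ exposed vertices. Take $t$ large. ∎

## 4 Counting Tracks

Replace $\Sigma$ by a nonempty subset $R$ that maximizes $X(R)/|R|^{d-1}$, and call this maximum $D$. It suffices to bound $D$, and we may assume $D\ge1$. Put $M=Dn^{d-1}=X(\Sigma)$.

The *depth* of a vertex $v$ of $R$ is the least size of a set $T\subseteq R$ such that $v\in U(R\setminus T)$. Such a set contains the support of $v$. Exposed vertices have depth $d$. The depths of the endpoints of an edge differ by at most 1, because we can add the label of the other endpoint to $T$.

**Lemma 4.1.** *Every $R\subseteq\Sigma$ has $O(kM)$ vertices of depth at most $k$.*

*Proof.* We first show that $R$ has $O(D|R|^{d-1})$ vertices of depth $d$. Let $v$ be such a vertex, with support $T=\{f_1,\dots,f_d\}$. Starting at $v$, for $i=1,\dots,d$ in turn, walk forward on the arc omitting $f_i$ to the first vertex whose label is not in $T$. The walk has $O(1)$ edges. Since degrees are bounded, only $O(|R|^{d-1})$ such walks fail by reaching the end of an arc, and each vertex is the endpoint of $O(1)$ walks.

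A successful walk ends at a vertex of $R\setminus T$. By (P), this vertex is exposed in $R\setminus T$. It is therefore exposed with probability at least $4^{-d}$ in a sample of $R$ of rate $1/2$. So there are at most $4^dD|R|^{d-1}$ endpoints, as required.

Now apply the Clarkson–Shor argument [11]. In a sample of rate $1/(k+1)$, a vertex of depth at most $k$ becomes a vertex of depth $d$ with probability at least $(k+1)^{-d}/3$. Samples with fewer than $d$ surfaces have no vertices, so the expected number of vertices of depth $d$ is $O(D(n/k)^{d-1})$. ∎

Fix $R\subseteq\Sigma$. Let $\mathbf k=(k_1,\dots,k_t)$ be positive integers with $k_{j+1}>2k_j$. A *$\mathbf k$-track* is a sequence $v_0,\dots,v_{2k_t-1}$ of consecutive vertices of an arc, in either direction, such that

- $v_0$ is exposed, and
- for every $j<t$, some $v_i$ with $2k_j\le i<k_{j+1}$ is exposed.

Its $j$-th *window* is $\{v_i : k_j\le i<2k_j\}$. A collection of tracks is *disjoint* if no two tracks on the same arc share a vertex.

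**Proposition 4.2.** *There is a constant $c\in(0,1]$ such that every disjoint collection of $\mathbf k$-tracks has size $O(Mk_1^{-c})$.*

The rest of this section proves the proposition. From a larger collection we will extract $t^{d-1}$ tracks, supported by $(d-1)t$ surfaces, whose $j$-th windows share a label for each $j$. This will contradict Corollary 3.3.

**A random vertex.** Put $\ell=k_1$, $K=\ell^c$ and $\kappa=\log K$. The constant $c$ is chosen at the end, and the implied constants in the argument do not depend on it. There are at most $dM$ tracks, so we may assume that $\ell$ is large in terms of $c$. In particular $K$ is large and $\log\ell\le K$. Suppose that there are at least $M/K$ tracks.

Color the surfaces randomly with $1,\dots,d$. Call a vertex *good* if its support has all $d$ colors and it is among the first $\ell$ vertices of a track on which its label has color $d$. That track is unique, and we denote it by $T(v)$. The expected number of good vertices is $\Omega(\ell M/K)$. Fix a coloring with at least $d\ell M/K^2$ of them, and let $v$ be a uniformly random good vertex. Then
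$$\Pr[v\in S]\le \frac{K^2}{dM}\qquad\text{for every set $S$ of at most $\ell$ vertices.}\tag{1}$$

For each $k$, divide the vertices of each arc into consecutive *$k$-segments* of $k$ vertices; the last segment may be shorter. Let $f_i(v)$ be the surface of color $i$ through $v$. Let $e_i(v)$ be the $\ell$-segment that contains $v$ on the arc omitting $f_i(v)$. We regard the arc as part of the segment's data, so $e_i(v)$ determines $f_j(v)$ for $j\ne i$. We drop the argument $v$ when it is clear.

Write $H$ for Shannon entropy and $I(\,\cdot\,;\cdot\mid\cdot\,)$ for conditional mutual information. All vertices of $e_i$ have depth at most $3\ell$. By Lemma 4.1, and because each arc has at most one short segment, $e_i$ takes $O(M)$ values. The pair $(e_i,f_i)$ determines $v$ up to $s$ choices. Hence
$$H(f_i\mid e_i)\ge H(v)-H(e_i)-\log s\ge\log\ell-O(\kappa).\tag{2}$$

The next lemma uses the two-dimensional structure of sheets.

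**Lemma 4.3.** *Let $i\ne j$ be colors and let $k\ge\ell$. Let $u$ be a random vertex, jointly distributed with $v$, at distance at most $2k$ from $v$ on the arc omitting $f_j(v)$. Suppose that*

*(a) $\Pr[u=w]\le K^2/(kM)$ for every vertex $w$;*

*(b) every edge lies between $v$ and $u$ with probability at most $K^2/M$;*

*(c) $H(u\mid v)\ge\log k-O(\kappa)$.*

*Let $e'$ be the $k$-segment that contains $u$ on the arc through $u$ omitting $f_i(v)$. Then $I(e';v\mid e_i(v))=O(\kappa)$.*

*Proof.* Write $e=e_i(v)$. Let $\tau$ be the support of $v$ without $f_i$ and $f_j$; it is determined by $e$. The segment $e$, the path from $v$ to $u$, and the segment $e'$ form a connected subgraph $\Pi$ of $G_\tau$. All its vertices have depth at most $5k$.

In every sheet, apply (S) with $\rho=kK^4$ to the subgraph induced by the vertices of depth at most $5k$. By Lemma 4.1, this deletes $O(M/K^4)$ edges in total. By (1), (a) and (b), a fixed edge belongs to $\Pi$ with probability at most $3K^2/M$. So $\Pi$ contains a deleted edge with probability $O(K^{-2})$.

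There are $O(M)$ short segments. By (a), the probability that $e'$ has fewer than $k/K^4$ vertices is therefore also $O(K^{-2})$.

If neither exception occurs, $e'$ is a segment with at least $k/K^4$ vertices inside the component that contains $e$. Given $e$, this leaves at most $2\rho^2K^4/k=2kK^{12}$ possibilities for $e'$. In all cases, $e$ leaves at most $5\ell k$ possibilities for $(v,u)$, and hence for $e'$. Conditioning on whether an exception occurs gives
$$H(e'\mid e)\le1+\log k+\log(2K^{12})+O(K^{-2})\log(5\ell)=\log k+O(\kappa).$$
On the other hand, $e'$ and $v$ determine the support of $u$. By (c), $H(e'\mid v)\ge\log k-O(\kappa)$. Subtracting proves the lemma. ∎

**Coarse channels.** A *channel* is a randomized function of a good vertex. Call it *$i$-coarse* if its output $Y$ on input $v$ satisfies $I(Y;v\mid e_i(v))=O(\kappa)$. We perform only a constant number of operations on channels, so the implied constants remain bounded.

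To *resample in direction $j$* is to replace $v$ by a uniformly random good vertex $v'$ with $e_j(v')=e_j(v)$. Then $v'$ has the same distribution as $v$, and $f_i(v')=f_i(v)$ for $i\ne j$.

**Lemma 4.4.** *Form a new channel by resampling in direction $j$ and then applying a given channel. The new channel is $j$-coarse, and it is $i$-coarse whenever the given one is.*

*Proof.* Let $Y'$ be its output. The distribution of $Y'$ given $v$ depends only on $e_j(v)$, which proves the first claim. For $i\ne j$, the chain rule gives
$$I(Y';v\mid e_i(v))\le I(e_i(v');v\mid e_i(v))+I(Y';v\mid e_i(v),e_i(v')).$$
The first term is $O(\kappa)$ by Lemma 4.3 with $u=v'$ and $k=\ell$. Here (a) holds because $v'$ is uniform, (b) follows from (1), and (c) follows from (2). Since $Y'$ is independent of $v$ given $v'$, the second term is at most
$$H(Y'\mid e_i(v'))-H(Y'\mid v')=I(Y';v'\mid e_i(v'))=O(\kappa).\qquad∎$$

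**Proof of Proposition 4.2.** We construct $d-1+t$ channels, each of which is $i$-coarse for every $i<d$.

For each $i<d$, start with the deterministic channel $e_i$, which is $i$-coarse. Apply Lemma 4.4 once for each $j<d$ other than $i$. The resulting channel is coarse in all directions $1,\dots,d-1$. Its output $S_i$ is an $\ell$-segment, and $f_i(v)$ is one of the labels on $S_i$.

For each $j\le t$, let $u_j$ be a uniformly random vertex in the $j$-th window of $T(v)$, and let $h_j$ be its label. For $i<d$, apply Lemma 4.3 with colors $i,d$, with $k=k_j$ and $u=u_j$. By (1), each track equals $T(v)$ with probability at most $K^2/(dM)$. A vertex lies on at most $d$ tracks and an edge on at most one, so (a) and (b) hold. Condition (c) is immediate. The surface $h_j$ is the member of the support of $e'$ outside $\tau$, so it is determined by $e'$ and $e_i(v)$. Thus $h_j$ is $i$-coarse.

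Run these channels independently given $v$, and put $Y=(S_1,\dots,S_{d-1},h_1,\dots,h_t)$. By conditional independence, $I(Y;v\mid e_i)$ is at most the sum of the corresponding quantities for the components. It is therefore $O(\kappa)$ for all $i<d$. Since $e_i$ determines $f_1,\dots,f_{i-1}$, the chain rule and (2) give
$$H(f_1,\dots,f_{d-1}\mid Y)\ge\sum_{i<d}H(f_i\mid e_i,Y)\ge\sum_{i<d}\big(H(f_i\mid e_i)-I(Y;v\mid e_i)\big)\ge(d-1-Cc)\log\ell,$$
where $C$ does not depend on $c$.

Fix a value of $Y$ that is compatible with at least $\ell^{d-1-Cc}$ tuples $(f_1,\dots,f_{d-1})$. These tuples form a $(d-1)$-uniform hypergraph on the at most $(d-1)\ell$ labels of $S_1,\dots,S_{d-1}$.

Erdős [13] proved that, for $r\ge2$ and large $N$, an $r$-uniform hypergraph with $N$ vertices and at least $N^{r-1/t^{r-1}}$ edges contains a complete $r$-partite hypergraph with parts of size $t$. Choose $c$ with $Cc\le1/(2t^{d-2})$. We obtain $(d-1)t$ surfaces that span $t^{d-1}$ of our tuples. For $d=2$ this is immediate. Each of these tuples is the support of a track whose $j$-th window contains the label $h_j$, for every $j$.

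Let $R'$ consist of these surfaces and $h_1,\dots,h_t$, so $|R'|\le dt$. Consider one of the $t^{d-1}$ tracks, and put $k_0=0$. For each $j\le t$, it has a vertex exposed in $R$ with index in $[2k_{j-1},k_j)$. The first vertex of $R'$ at or after that vertex along the track has index less than $2k_j$, because $h_j\in R'$. By (P), it is exposed in $R'$.

Each track thus carries $t$ distinct exposed vertices of $R'$. A vertex lies on $d$ arcs, so $X(R')\ge t^d/d$. This contradicts Corollary 3.3. ∎

## 5 Choosing the Scales

We use the Ackermann hierarchy as defined in [17]. Put $A_1(x)=2x$, and for $r\ge2$ put $A_r(0)=1$ and $A_r(x+1)=A_{r-1}(A_r(x))$. Then $\alpha(n)=\min\{r:A_r(3)\ge n\}$.

A tuple $z=(z_1,\dots,z_u)$ of nonnegative integers *interleaves* a set $S$ if there are $y_1,\dots,y_u\in S$ with
$$z_1\le y_1<z_2\le y_2<\dots<z_u\le y_u.$$
The *weight* of $z$ is $3^{-2tz_1}$.

**Lemma 5.1.** *For $1\le u\le2t$, $r\ge1$ and $x\ge0$, there is a family $\mathcal F(u,r,x)$ of $u$-tuples of total weight at most $(2x+1)^u$, such that every set of at least $\binom{u+r-1}{r}$ integers in $[0,A_r(x))$ is interleaved by one of them.*

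*Proof.* For $u=1$ take the single tuple $(0)$. For $r=1$ take all $u$-tuples from $[0,2x)$. Otherwise put $b_i=A_r(i)$, and for each $0\le i<x$ include

1. the tuples of $\mathcal F(u,r-1,b_i)$, with $b_i$ added to every entry;
2. the tuples of $\mathcal F(u-1,r,i)$, with the entry $b_i$ appended.

Since $2b_i+1\le3^{b_i}$, the total weight is at most $\sum_{i<x}\big(1+(2i+1)^{u-1}\big)\le(2x+1)^u$.

Given a set $S$ of the stated size, choose $i$ with $\max S\in[b_i,b_{i+1})$. Suppose that at least $\binom{u+r-2}{r-1}$ elements of $S$ are at least $b_i$. Then a tuple of the first kind interleaves $S$, because $b_{i+1}=A_{r-1}(b_i)$. Otherwise at least $\binom{u+r-2}{r}$ elements are below $b_i$, and a tuple of the second kind works, with $y_u=\max S$. ∎

Let $c$ be as in Proposition 4.2, and fix an integer $\Theta\ge2$ with $\Theta^c\ge3^{2t}$. We may assume that $n$ is large. Put
$$L=\binom{2t+\alpha(n)-1}{\alpha(n)},\qquad B=(2\Theta)^{2L}=2^{O(\alpha(n)^{2t-1})}.$$

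**Lemma 5.2.** *For all $R\subseteq\Sigma$ and $k\ge1$, we have $I_k(R)=O(Bn^{d-1}+BMk^{-c})$.*

*Proof.* Since $I_k$ is nonincreasing and $I_1\le2^dM$, it suffices to bound $I_{2k}$. Assign each $2k$-isolated corner to an arc and side on which it is isolated. On every arc, keep the side with the most assigned corners and mark their vertices. There are at least $I_{2k}/2^d$ marks, and marks on one arc are more than $2k$ apart.

Divide the marks of each arc into consecutive groups of $B$, discarding $O(Bn^{d-1})$ leftover marks. We show that there are $O(Mk^{-c})$ groups.

Define the *scale* of a distance $\delta>2k$ as $\lfloor\log_\Theta(\delta/2k)\rfloor$. Arcs have at most $sn$ vertices, so scales lie in $[0,n)$. We claim that among any $(2\Theta)^m$ or more marks on an arc there is one whose distances to the others have at least $m$ different scales. This is trivial for $m=0$. Otherwise let $\Delta$ be the diameter of the set. Cut its span into $2\Theta$ equal intervals, and apply induction to the one with the most marks. The resulting mark is at distance at least $\Delta/2$ from some mark of the set. This is at least $\Theta$ times any distance inside the interval, so it contributes a new scale.

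Each group therefore contains a mark $v_0$ whose distances to the marks in one direction have at least $L$ scales. Some $z\in\mathcal F(2t,\alpha(n),3)$ interleaves these scales. Put $k_j=k\Theta^{z_{2j-1}}$ for $j\le t$. There are marks in that direction at distances $\delta_j$ from $v_0$ with
$$2k_j\le\delta_j<2k\Theta^{z_{2j}},$$
and the right-hand side is at most $k_{j+1}$ when $j<t$. So the span of the group contains a $(k_1,\dots,k_t)$-track.

The tracks obtained for a fixed $z$ form a disjoint collection. By Proposition 4.2 and Lemma 5.1, the number of groups is
$$\sum_z O\big(M(k\Theta^{z_1})^{-c}\big)=O\big(7^{2t}Mk^{-c}\big).\qquad∎$$

**Proof of Theorem 1.2.** By Lemma 5.2, we may apply Lemma 3.2 to $\Sigma$ with $P=C'Bn^{d-1}$ and $Q=C'BM$, for a constant $C'$. This gives $M=O(BMD^{-\eta})$, so
$$D=O(B^{1/\eta})=2^{O(\alpha(n)^{2t-1})}.$$
Agarwal, Sharir and Shor [4] proved that $\lambda_{2m+2}(n)\ge n\,2^{\alpha(n)^m/m!-O(\alpha(n)^{m-1})}$ for every fixed $m\ge1$. Hence $D=O(\lambda_q(n)/n)$ for $q=4t+2$. ∎

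**Proof of Theorem 1.1.** Let $Z$ be the further surface, or a point of the given cell. Let $U(R)$ be the union of the cells of $R$ that meet $Z$. This is a region rule with $O(|R|^{d-1})$ cells, so Theorem 1.2 applies. ∎

## 6 Proximity Graphs of Moving Points

**Outer boundaries.** Let $n$ compact semi-algebraic shapes move in the plane during a bounded time interval, sweeping compact solids of constant description complexity in $\mathbb R^3$. Assume that the boundaries of these solids are in general position. At all times, the unbounded face lies in the unbounded cell of these boundaries.

A change of that face involving three shapes is a vertex of this cell, and only $O(n^2)$ changes involve fewer shapes. By Theorem 1.1, the outer boundary changes $O(n\lambda_q(n))$ times. For congruent disks, this boundary is dual to the outer boundary of the alpha-shape of their centers [12].

**Proof of Theorem 1.3.** The RNG is determined by the comparisons between the side lengths of all triangles. Each comparison changes $O(1)$ times, which gives the upper bound. For the lower bound we identify the plane with $\mathbb C$ and start with fresh notation.

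***One point on a circle:*** Fix $m\ge2$, and put $\rho=4m$ and $\omega=e^{\mathrm i\pi/3}$. Let $\Gamma$ be the circle of radius $\rho$ parametrized by
$$p(0)=1,\qquad p'(\theta)=e^{-\mathrm i(\pi/6+\theta/\rho)}.$$
Put $a(\theta)=\omega p(\theta)$, so that $0,p(\theta),a(\theta)$ form an equilateral triangle.

The circle $\Gamma$ is tangent at $1$ to the bisector of $0$ and $\omega$, and otherwise lies on the side of $0$. The circle $\omega\Gamma$ is tangent at $\omega$ to the unit circle centered at $1$, and otherwise lies outside it. Thus, for small $\theta>0$,
$$|p(\theta)-a(0)|>|p(\theta)-a(\theta)|,\qquad |p(0)-a(\theta)|>|p(0)-a(0)|.$$
Choose small $\theta_1>\dots>\theta_m>0$, each small enough in terms of its predecessors, and put $a_j=a(\theta_j)$. By continuity,
$$|p(\theta_j)-a_l|>|p(\theta_j)-a_j|\qquad\text{for all } l\ne j.\tag{3}$$

Fix $j$. Put $\varphi=-\arg p(\theta_j)=\theta_j/2+O(\theta_j^2)$ and $\sigma=\varphi-\theta_j/\rho$, so $0<\sigma<\varphi<\pi/6$. For $p=p(\theta_j+\tau)$ and $r=-\mathrm ix$, Taylor expansion gives
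$$F:=|p-r|^2-|p-a_j|^2=2|a_j|\,(\tau\sin\sigma-x\sin\varphi)+O(\tau^2+x^2),$$
$$G:=|a_j-r|^2-|a_j-p|^2=2|a_j|\,\big(x\cos(\tfrac\pi6+\varphi)-\tau\cos(\tfrac\pi6+\sigma)\big)+O(\tau^2+x^2).$$
The point $r$ blocks the edge $pa_j$ exactly when $F<0$ and $G<0$. For small positive $\tau=x$, both are negative. If $x/\tau$ is small then $F>0$, and if $\tau/x$ is small then $G>0$.

Take a sufficiently small $\varepsilon>0$, and add the points $r_k=-\mathrm i\varepsilon^{2k}$ for $k=1,\dots,m$. Consider the positions $\tau=\varepsilon^h$ for $h=2,\dots,2m+1$. For even $h$, the point $r_{h/2}$ blocks $pa_j$. For odd $h$, no $r_k$ blocks it, and by (3) no $a_l$ does. So, as $p$ traverses $\Gamma$, each edge $pa_j$ appears or disappears at least $2m-1$ times.

***Constant velocities:*** Now let $m$ equally spaced points rotate along $\Gamma$. They are at least 16 apart, while the edges above have length less than 2, so they do not block one another's edges. One revolution causes at least $m^2(2m-1)$ changes.

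We simulate the rotation by linear motion, a device also used in [3]. Let $o$ be the center of $\Gamma$. Give each stationary point $z$ the trajectory $(z-o)(1+\mathrm it)$. Give each rotating point with initial position $w$ the trajectory $(w-o)(1-\mathrm it)$. Dividing by $1+\mathrm it$ and adding $o$ is a similarity, so it preserves the RNG. It returns every $z$ to its place, and sends the rotating point to
$$o+(w-o)\frac{1-\mathrm it}{1+\mathrm it}.$$
As $t$ ranges over $\mathbb R$, this point traverses all of $\Gamma$ except one position. Choose the initial positions so that the omitted ones avoid the short arc used above.

We obtain $\Omega(n^3)$ changes with $n=3m$ points. The construction rests on finitely many strict inequalities, so it survives a small perturbation into general position. ∎

## 7 Conclusion

We proved that a single cell or a zone in an arrangement of $n$ semi-algebraic surfaces in $\mathbb R^d$ has complexity $O(n^{d-2}\lambda_q(n))$, as does every region whose sub-arrangements contribute few cells. We also showed that the trivial cubic bound for the kinetic relative neighborhood graph is tight. The methods leave two questions unanswered.

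(i) Is it enough in Theorem 1.2 to assume that any $r$ surfaces have $o(r^d)$ exposed vertices? The bound on the number of cells enters only through Lemma 3.1. It is the reason that our result covers the outer boundary of the alpha-shape but not its holes.

(ii) What is the smallest valid order $q$? Our value is explicit in principle but very large.
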